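\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[textwidth=6in,textheight=8.5in,centering]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\kk}{\mathsf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}

\title[Riemann solutions of arbitrary amplitude]{Nonlinear stability of Riemann solutions of arbitrary amplitude for the compressible Navier-Stokes equations with zero heat conductivity}
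\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the one-dimensional viscous ideal gas without heat conduction, we prove that the viscous counterpart of every vacuum-free Riemann solution is asymptotically stable. The shocks, the rarefactions and the contact discontinuity may all be arbitrarily strong, the adiabatic exponent is any $\gamma>1$, and no spectral or zero-mass condition is assumed. The initial pressure and entropy may be discontinuous. Up to shifts of the shocks, the pressure and velocity converge uniformly to the composite wave, and the entropy perturbation converges uniformly to a stationary function. Strong shocks are treated with an explicit Lyapunov functional for the Rankine-Hugoniot fluxes, which is matched to the relative entropy away from the shock layer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

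In Lagrangian coordinates, a viscous polytropic gas that conducts no heat obeys
\begin{equation}\label{NS}
\begin{cases}
v_t-u_x=0,& x\in\R,\ t>0,\\
u_t+p_x=\big(\mu\frac{u_x}{v}\big)_x,\\
\big(e+\frac{u^2}2\big)_t+(pu)_x=\big(\mu\frac{uu_x}{v}\big)_x,
\end{cases}
\qquad e=\frac{pv}{\gamma-1},\quad\gamma>1.
\end{equation}
The unknowns are the specific volume $v$, the velocity $u$ and the pressure $p$. After rescaling $(t,x)$ we may take $\mu=1$. We normalize the entropy as $s=\log(pv^\gamma)$ and write $U=(p,u,s)$. With $q=u_x/v$ and the effective pressure $P=p-q$, the system gives
\begin{equation}\label{sys}
\begin{gathered}
v_t=qv,\qquad p_t=-q(q+\gamma P),\qquad s_t=(\gamma-1)q^2/p,\\
u_t+P_x=0,\qquad vP_t+\gamma Pu_x=P_{xx}.
\end{gathered}
\end{equation}
The entropy mode is undamped, so the Shizuta-Kawashima condition \cite{SK} fails; see \cite{Liu}.

When heat conduction is present, the stability of weak waves is well understood. Weak shocks were treated by antiderivative methods in \cite{MN85,KM,Good}, and rarefactions in \cite{MN86}. Kang-Vasseur-Wang \cite{KVW23,KVW25} combined the two by $a$-contraction with shifts. In related problems, \cite{HKLO,HK} allow a strong rarefaction, while the shock and the contact wave remain weak.

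Less is known about strong shocks. Mascia-Zumbrun \cite{MZ} deduce the nonlinear stability of a single shock from spectral stability, under the Shizuta-Kawashima condition. For the heat-conducting gas, spectral stability was studied numerically in \cite{HLZ}, and Humpherys \cite{Hum} recently proved it for sufficiently strong shocks. For the isentropic gas with suitable density-dependent viscosity, shocks of any strength are stable under zero-mass perturbations \cite{MW,VY}.

For \eqref{NS} itself, Liu-Zeng \cite{LZ} treated constant states and Hu-Yin \cite{HY} treated rarefactions. The work closest to ours is that of Guo-Li-Wu-Xu \cite{GLWX}. They prove that a weak 1-rarefaction followed by a weak 3-shock is stable under small $H^1$ perturbations. They announce the case of two shocks, and they leave open every pattern that contains a contact discontinuity.

Here we treat all wave patterns and remove the smallness of all three waves.

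\subsection{Riemann problem for the inviscid system}

The Euler system has characteristic speeds $-\lambda,0,\lambda$, where $\lambda=\sqrt{\gamma p/v}$. A Riemann solution without vacuum has four constant states
\[
U_-,\qquad U_l=(p_m,u_m,s_l),\qquad U_r=(p_m,u_m,s_r),\qquad U_+ .
\]
They are separated by a 1-wave, a contact discontinuity at $x=0$, and a 3-wave \cite{Smoller}. Each outer wave is a Lax shock or a rarefaction. Their strengths are $\delta_1=|u_m-u_-|$ and $\delta_3=|u_+-u_m|$. A wave of zero strength counts as a rarefaction.

Given $L_3\ge1$, we define a viscous 3-wave $U^3$ located near $x=L_3$. For a shock of speed $\sigma>0$, it is the traveling wave \eqref{profile} with a shift:
\[
U^3=U^S(\xi),\qquad \xi=x-\sigma t-L_3-X_3(t),\qquad X_3(0)=0 .
\]
For a rarefaction, we set $X_3=0$ and let $U^3=U^R$ be the smooth simple wave of the Euler system for which $w=\lambda(U^R)$ solves
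\[
w_t+ww_x=0,\qquad w(0,x)=\frac{\lambda(U_+)+\lambda(U_r)}2+\frac{\lambda(U_+)-\lambda(U_r)}2\tanh\frac{x-L_3}{\sqrt{L_3}} .
\]
The wave $U^1$, located near $x=-L_1$ and with shift $X_1$, is defined through the symmetry $(x,u)\mapsto(-x,-u)$.

A \emph{contact wave} is a function $U^C=(p_m,u_m,s^C(x))$, where $s^C$ is bounded and measurable, equals $s_l$ for $x<-1$, and equals $s_r$ for $x>1$. It is a stationary solution of \eqref{NS}. The inviscid discontinuity is one example. Fix a smooth nondecreasing $\varkappa$ with $\varkappa=0$ on $x\le1$ and $\varkappa=1$ on $x\ge2$. The composite wave is
\begin{equation}\label{comp}
\bar U=(\bar p,\bar u,\bar s)=U^C+\varkappa(-x)(U^1-U_l)+\varkappa(x)(U^3-U_r).
\end{equation}
We measure the perturbation $V=(W,\psi,\zeta)=U-\bar U$ in the norm
\[
\|V\|_*=\|V\|_{L^2}+\|V\|_{L^\infty}+\|\psi_x\|_{L^2}.
\]

\subsection{The main results}

\begin{theorem}\label{main}
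Let $\gamma>1$ and let $\cK\subset(0,\infty)\times\R^2$ be compact. There are positive constants $\eps_0,L_0,c,C$, depending only on $\gamma$ and $\cK$, with the following property.

Take any Riemann solution whose four states lie in $\cK$, and any contact wave with values in $\cK$. For $i=1,3$, choose $L_i$ and define $\omega_i$ by
\begin{equation}\label{sep}
\begin{aligned}
L_i&\ge L_0,&\omega_i&=\delta_i^{1/4}L_i^{-1/8}&&\text{if the $i$-wave is a rarefaction},\\
\delta_iL_i&\ge L_0,&\omega_i&=\ee^{-c\delta_iL_i}&&\text{if the $i$-wave is a shock}.
\end{aligned}
\end{equation}
Put $\omega=\omega_1+\omega_3$. If $\eps:=\|U_0-\bar U(0)\|_*\le\eps_0$, then \eqref{NS} has a unique global solution with data $U_0$ in the class \eqref{class}, and there are Lipschitz shifts such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(Uniform stability.)} $\sup_{t\ge0}\|U(t)-\bar U(t)\|_*\le C(\eps+\omega)$.
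\item \textup{(Pressure and velocity.)} $\|(p-\bar p,u-\bar u)(t)\|_{L^\infty}\to0$ as $t\to\infty$.
\item \textup{(Entropy.)} There is $\zeta_\infty\in L^2\cap L^\infty$ such that $\|s(t)-\bar s(t)-\zeta_\infty\|_{L^\infty}\to0$.
\item \textup{(Shifts.)} $\dot X_i(t)\to0$.
\item \textup{(Regularity.)} If $V(0)\in H^1$, then $\sup_{t\ge0}\|V(t)\|_{H^1}\le C(\|V(0)\|_{H^1}+\omega)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Every vacuum-free Riemann solution is covered, since $\cK$ is arbitrary. The function $\zeta_\infty$ cannot be omitted, because $(p_m,u_m,s(x))$ is stationary for every bounded $s$ (cf.\ \cite{LZ,GLWX}). By \textup{(ii)} and \textup{(iii)}, the volume and the temperature also have a uniform asymptotic description.
\end{remark}

\begin{remark}
The perturbation is small, and \eqref{sep} asks that the waves be separated initially. We make no claim for large perturbations, such as step data with strong outer waves.
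\end{remark}

\begin{corollary}[A single shock of any strength]\label{cor1}
For every viscous shock $U^S$ there are $\eps_0,C>0$ such that $\eps=\|U_0-U^S\|_*\le\eps_0$ implies
\[
\sup_{t\ge0}\|U(t)-U^S(\cdot-\sigma t-X(t))\|_*\le C\eps
\]
for some Lipschitz shift $X$, and \textup{(ii)--(iv)} hold for the shifted profile.
\end{corollary}

The constants in Theorem \ref{main} do not degenerate as the waves become weak. This gives the next statement.

\begin{corollary}[Weak outer waves]\label{cor2}
Let the four states lie in $\cK$, let $U^C$ be the inviscid contact discontinuity, of any strength, and let $U^0=U_\pm$ for $\pm x>0$. Suppose that
\[
\delta=\delta_1+\delta_3\qquad\text{and}\qquad \eps=\|U_0-U^0\|_{L^2\cap L^\infty}+\|u_{0x}\|_{L^2}
\]
are smaller than a constant depending only on $\gamma$ and $\cK$. Let $\widetilde U$ be the superposition of $U^C$, the centered rarefactions and the suitably shifted viscous shocks. Then
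\[
\sup_{t>0}\|U-\widetilde U\|_{L^2\cap L^\infty}\le C(\eps+\delta^{1/4}),
\]
and \textup{(ii)--(iv)} hold with $\widetilde U$ in place of $\bar U$. If $s_l=s_r$ and $U_{0x}\in L^2$, then also $\sup_t\|U_x\|_{L^2}\le C(\eps+\|U_{0x}\|_{L^2}+\delta^{1/4})$.
\end{corollary}

For a 1-rarefaction, a 3-shock and $s_l=s_r$, Corollary \ref{cor2} contains assertions (i)--(iv) of \cite[Theorem 1.1]{GLWX}, with the exponent $\frac18$ replaced by $\frac14$.

\subsection{Main difficulties and key ideas of the proof}

\smallskip\noindent\textbf{(i) The contact discontinuity.}
The weighted estimate for $s_x$ in \cite{GLWX} needs each wave to move across the particle paths, and a contact wave does not. We close the estimates without differentiating $s$, $v$ or $p$ in $x$. The equation for $P$ can be tested with $P_t$ for any bounded positive $v$, and $p$ and $s$ are then bounded along each particle path. The effective flux is a standard tool for rough solutions \cite{Hoff}, and its parabolic equation appears in \cite{Li,GLWX}. We take from \cite{GLWX} the observation that a particle spends a limited time in a shock layer.

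\smallskip\noindent\textbf{(ii) Strong shocks.}
The three Rankine-Hugoniot fluxes are constant on every translate of the profile. Their deviations satisfy the same linearized system as the antiderivatives in \cite{MN85,KM}, but they need no zero-mass condition. Flux coordinates are familiar from Evans function computations \cite{BHLZ}. In Lemma \ref{lyap} we find an explicit Lyapunov functional for this system, valid for all Mach numbers and all $\gamma>1$.

\smallskip\noindent\textbf{(iii) Matching with the far field.}
This functional is only used near the shock. Cutting it off behind the shock produces a good term for the outgoing waves and a bad term for the incoming wave. Switching on the relative entropy in the same region produces the opposite signs. An algebraic inequality, \eqref{gap}, shows that a suitable sum is good for all three families. Weighting the characteristic families separately goes back to Goodman \cite{Good}. For weak shocks we use instead the $a$-contraction argument of \cite{KVW23,KVW25}.

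\smallskip
Section 2 collects the properties of the waves. Section 3 reduces the theorem to an a priori estimate, which is proved in Sections 4 and 5.

\smallskip\noindent$\bullet$ {\bf Notation.} The constants $c,C$, and those in $O(\cdot)$ and $\sim$, depend only on $\gamma$ and $\cK$. Further dependence is shown by subscripts. We write $\|\cdot\|$ for the $L^2(\R)$ norm. Time derivatives are always taken at fixed $x$.

\section{Preliminaries}

In the first two subsections we describe the 3-wave and drop the index $3$.

\subsection{Approximate rarefaction waves}

The following is a rescaled form of the standard estimates in \cite{MN86}, which are obtained by solving the Burgers equation along characteristics.

\begin{lemma}\label{rare}
Let $l=\sqrt L$ and $\tau=1+\delta t/l$. Then $U^R_t=-\lambda(U^R) U^R_x$, and $|\partial_x^jU^R|\le Cu^R_x$ for $1\le j\le3$. For $1\le r\le\infty$,
\[
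\|U^R_x\|_{L^r}\le C\delta(l\tau)^{-1+1/r},\qquad
\|(U^R_{xx},U^R_{xxx})\|_{L^r}\le C\delta l^{-2+1/r}\tau^{-1}.
\]
For $x\le2$, the function $U^R-U_r$ and its first three derivatives are $O(\delta\ee^{-c(L+t)/l})$. Finally, $U^R$ approaches the centered rarefaction uniformly as $t\to\infty$.
\end{lemma}

\subsection{Viscous shock waves}

The profile is classical and explicit. Integrating the traveling wave equations gives
\begin{equation}\label{profile}
u^S=u_++\delta z,\quad v^S=v_+-\frac\delta\sigma z,\quad P^S=p_++\sigma\delta z,\quad \sigma^2e^S-\tfrac12(P^S)^2=\text{const}.
\end{equation}
The relation $u_x=(\gamma-1)e-Pv$ then becomes
\begin{equation}\label{logistic}
z'=-\tfrac{\gamma+1}2\delta z(1-z),\qquad \tfrac{\gamma+1}2\delta=\sigma v_+-\gamma p_+/\sigma .
\end{equation}
We normalize $z(0)=\frac12$. The derivatives of order $j\ge1$ of $v^S,u^S,p^S,P^S$ are $O(\delta^{j-1}|u^S_\xi|)$. By \eqref{sys}, those of $s^S$ are $O(|u^S_\xi|^2)$.

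\subsection{Error terms of the composite wave}

Put $\bar v=v(\bar p,\bar s)$, $\bar q=\bar u_x/\bar v$ and $\bar P=\bar p-\bar q$. Let $\dot X$ stand for $\dot X_3$ on $x>1$ and for $\dot X_1$ on $x<-1$. Terms containing $\dot X$ are zero on $|x|\le1$. Define
\begin{align*}
r_u&=\bar u_t+\bar P_x+\dot X\bar u_x,&
r_p&=\bar p_t+\bar q(\bar q+\gamma\bar P)+\dot X\bar p_x,\\
r_s&=\bar s_t-(\gamma-1)\bar q^2/\bar p+\dot X\bar s_x,&
r_P&=\bar v(\bar P_t+\dot X\bar P_x)+\gamma\bar P\bar u_x-\bar P_{xx}.
\end{align*}
Let $\rho=\rho_1+\rho_3$, where $\rho_i(t)=\delta_i\ee^{-c\delta_i(L_i+t)}$ for a shock and $\rho_i(t)=\delta_i\ee^{-c(L_i+t)/\sqrt{L_i}}$ for a rarefaction. Set
\[
\kk=|\bar u_x|\quad\text{for }|x|>2,\qquad \kk=\rho(t)\quad\text{for }|x|\le2 .
\]
The constant $c$ in $\rho$ and $\omega$ will be decreased once, in Subsection \ref{sec:strong}. Both $\omega$ and $\sup\rho$ are small when $L_0$ is large.

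\begin{lemma}\label{res}
Suppose that each $|\dot X_i|$ is at most half the corresponding shock speed. Then $\bar q$ and the first derivatives of $\bar p,\bar u,\bar P,\bar p_x,\bar u_x$ are $O(\kk)$, and
\begin{equation}\label{cross}
\sup_x\int_0^\infty\kk^2\,dt\le C .
\end{equation}
Moreover, the following norms over $t\in(0,\infty)$ are at most $C\omega$:
\[
\|\rho\|_{L^1},\quad \|(r_p,r_s)\|_{L^1H^1},\quad \|r_u\|_{L^{4/3}L^1},\quad \|(r_u,r_p)\|_{L^2H^1},\quad\|r_P\|_{L^2L^2}.
\]
\end{lemma}

\begin{proof}
The pointwise bounds follow from the preceding subsections. For a rarefaction $\kk\le C/(1+t)$. For a shock, the change of variable $t\mapsto\xi$ gives $\int\kk\,dt\le C\delta$. This proves \eqref{cross}.

The errors vanish on $|x|\le1$. On $1\le|x|\le2$ they are $O(\rho)$, and so are the derivatives that occur above. On $x>2$ they vanish for a shock. For a rarefaction, $r_p=-(\gamma-1)\bar q^2$, $r_s=r_p/\bar p$, $r_u=-\bar q_x$, and $r_{u,x},r_P=O(|U^R_{xx}|+|U^R_{xxx}|+|U^R_x|^2)$. By Lemma \ref{rare}, the $L^{4/3}L^1$ norm is $O((\delta/l)^{1/4})$ and the other norms are $O((\delta/l)^{1/2})$.
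\end{proof}

\section{Proof of the main results}

Write $\phi=v-\bar v$, $\Pi=P-\bar P$ and $Q=q-\bar q=W-\Pi$. From \eqref{sys} we obtain
\begin{equation}\label{pert}
\begin{aligned}
&\psi_t+\Pi_x=\dot X\bar u_x-r_u,\qquad \psi_x=vQ+\bar q\phi,\\
&W_t+(\gamma P+q+\bar q)Q=-\gamma\bar q\Pi+\dot X\bar p_x-r_p,\\
&\zeta_t=(\gamma-1)(q^2/p-\bar q^2/\bar p)+\dot X\bar s_x-r_s,\\
&v\Pi_t-\Pi_{xx}=f:=-\gamma(Pvq-\bar P\bar v\bar q)-\phi\bar P_t+\dot X\bar v\bar P_x-r_P .
\end{aligned}
\end{equation}
We consider solutions such that, on bounded time intervals,
\begin{equation}\label{class}
p^{\pm1},v^{\pm1}\in L^\infty,\quad V\in C_tL^2,\quad \Pi\in C_tL^2\cap L^2_tH^1,\quad\sqrt t\,\Pi_t\in L^2_tL^2 .
\end{equation}
This class does not depend on the Lipschitz shifts.

\subsection{Local existence}

\begin{lemma}\label{local}
There is $t_0>0$ such that, for small $\eps+\omega$ and constant shifts, a unique solution exists on $[0,t_0]$. It satisfies
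\[
\sup_{t\le t_0}\|V\|_*+\|\Pi\|_{L^2H^1}+\|\Pi(t_0)\|_{H^1}\le C(\eps+\omega).
\]
If $\Pi(0)\in H^1$, then $\Pi\in C_tH^1$ and $\Pi_t\in L^2_tL^2$. The same holds from any later initial time.
\end{lemma}

\begin{proof}
With $q=p-P$, the equations for $v,p,P$ in \eqref{sys} form a closed system. Let $\mathcal X=C([0,t_0];L^2)\cap L^2(0,t_0;H^1)$, which embeds in $L^4L^\infty$. Given $\Pi$ in the unit ball of $\mathcal X$, solve the ordinary differential equations for $p$ and $v$ at each $x$. For small $t_0$, the solutions stay in a fixed compact subset of $(0,\infty)$. The pair $(W,\phi)$ is bounded in $L^2\cap L^\infty$ by $C(\eps+\omega+\|\Pi\|_{\mathcal X})$, and it is a Lipschitz function of $\Pi$.

Next solve $v\hat\Pi_t-\hat\Pi_{xx}=f$ with $\hat\Pi(0)=\Pi(0)$. Since $v_t\in L^1L^\infty$, testing with $\hat\Pi$ and with $t\hat\Pi_t$ gives
\[
\|\hat\Pi\|_{\mathcal X}+\|\sqrt t\,\hat\Pi_t\|_{L^2L^2}+\sup_t\sqrt t\,\|\hat\Pi_x\|\le C(\eps+\|f\|_{L^2L^2})\le C(\eps+\omega+t_0^{1/4}\|\Pi\|_{\mathcal X}).
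\]
For the difference of two iterates, the only new source is $(v_1-v_2)\hat\Pi_t$, and $\|(v_1-v_2)(t)\|_{L^\infty}\le Ct^{3/4}\|\Pi_1-\Pi_2\|_{\mathcal X}$. Hence $\Pi\mapsto\hat\Pi$ is a contraction for small $t_0$, and the same estimate gives uniqueness.

The equations imply $(v(p-P))_t=-P_{xx}$. Thus $u=u_0-\int_0^tP_x$ satisfies $u_x=v(p-P)$, and we have solved \eqref{NS}. If $\Pi(0)\in H^1$, test with $\Pi_t$.
\end{proof}

\subsection{Construction of the shifts}

A threshold $\delta_*>0$ will be fixed in Subsection \ref{sec:weak}. Let $\Upsilon\ge0$ be a fixed smooth function with integral one and support in $[-1,1]$. For a 3-shock we put $X_3=0$ on $[0,t_0]$, and afterwards
\begin{equation}\label{shift}
\dot X_3=\frac{\gamma+1}{v_r\delta_3}\int_2^\infty|\bar u_x|\,\psi\,dx\quad\text{if }\delta_3\le\delta_*,\qquad
\dot X_3=\int_\R\Upsilon(\xi)\,\psi\,dx\quad\text{if }\delta_3>\delta_* .
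\end{equation}
The shift of a 1-shock is defined by symmetry. The right-hand sides are Lipschitz in the shift, so these equations are solvable. They give $|\dot X|\le C\|\psi\|_{L^\infty}$.

\subsection{A priori estimates}

Set
\[
\cE=\|V\|^2+\|\Pi\|_{H^1}^2,\qquad
\cD=\int_\R\big[Q^2+\Pi_x^2+\Pi_t^2+\kk(W^2+\zeta^2)+\kk^2\dot X^2\big]dx .
\]

\begin{proposition}\label{apriori}
There are $\eps_1,L_0,C>0$ such that, if \eqref{sep} holds and
\begin{equation}\label{ass}
\cE+\|V\|_{L^\infty}^2\le\eps_1^2\qquad\text{on }[t_0,T],
\end{equation}
then
\[
\sup_{[t_0,T]}\big(\cE+\|V\|^2_{L^\infty}\big)+\int_{t_0}^T\cD\,dt\le C\big(\cE(t_0)+\|V(t_0)\|_{L^\infty}^2+\omega^2\big).
\]
\end{proposition}

Under \eqref{ass}, the quantities $V,\phi,\Pi,Q,\dot X$ are uniformly $O(\eps_1)$, and \eqref{pert} gives
\begin{equation}\label{fbound}
|\psi_x|\le C\big(|Q|+\kk(|W|+|\zeta|)\big),\qquad |f|\le C\big(|Q|+\kk(|W|+|\zeta|+|\dot X|)\big)+|r_P| .
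\end{equation}

\subsection{Global existence and nonlinear stability}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eps_0$ small and $L_0$ large. Lemma \ref{local}, Proposition \ref{apriori} and continuation in time give a global solution, assertion (i), and $\int_{t_0}^\infty\cD\,dt\le C(\eps+\omega)^2$.

By \eqref{pert}, \eqref{fbound} and Lemma \ref{res}, the functions $\psi_x,\psi_{xt},\Pi_x,\Pi_t,\Pi_{xx}$ belong to $L^2((t_0,\infty)\times\R)$. Hence $\|(\psi_x,\Pi_x)\|^2$ and its time derivative are integrable, and this quantity tends to zero. Interpolation gives $\|(\psi,\Pi)\|_{L^\infty}\to0$, which proves (iv). Lemma \ref{paths} below then gives $\|Q\|_{L^\infty}\to0$ and shows that $\zeta(t)$ is Cauchy in $L^\infty$. Its limit lies in $L^2$ by Fatou's lemma. This proves (ii) and (iii). Assertion (v) is the last part of Lemma \ref{paths}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
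We may assume $\eps>0$ and consider a 3-shock. Take $U_-=U_l=U_r$, and translate the data by a distance $L_3$ so large that $\omega\le\eps$. The difference between $\bar U$ and the shifted profile is $O(\omega)$ in $\|\cdot\|_*$ and tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $L_i=L_0$ for a rarefaction and $L_i=\delta_i^{-5/4}$ for a shock. Then \eqref{sep} holds, $\omega\le C\delta^{1/4}$, and
\[
\|\bar U(0)-U^0\|_{L^2\cap L^\infty}+\|\bar u_x(0)\|\le C\sum_i\delta_i\sqrt{L_i}\le C\delta^{1/4}.
\]
So Theorem \ref{main} applies. By $L^1$ contraction for the Burgers equation, a smooth rarefaction stays within $C\delta$ of the centered one in $L^1\cap L^\infty$. Therefore $\bar U-\widetilde U$ is $O(\delta^{1/4})$ in $L^2\cap L^\infty$, and it tends to zero uniformly. If $s_l=s_r$, then $\|\bar U_x\|\le C\delta$, and (v) gives the last claim.
\end{proof}

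\section{Relative entropy estimates}

From now on we assume \eqref{ass}.

\subsection{Relative entropy method}

We use the acoustic part of the relative entropy,
\[
\eta=\frac{\psi^2}2+e+\bar pv-\frac{\gamma}{\gamma-1}\bar p^{\,1-1/\gamma}\ee^{s/\gamma}
=\frac{\psi^2}2+\frac{\bar v}{2\gamma\bar p}W^2+O(|V|W^2).
\]
With $r=p/\bar p$, the equations \eqref{sys} give
\[
\eta_t=\psi\psi_t-Wu_x+v\bar p_t(1-r^{1/\gamma})+vq^2(1-r^{1/\gamma-1}).
\]
Insert \eqref{pert} and $\bar p_t=-\gamma\bar p\bar q+(\gamma-1)\bar q^2-\dot X\bar p_x+r_p$. Use $v/\bar v=r^{-1/\gamma}\ee^{\zeta/\gamma}$ and $(\gamma-1)(1-r^{1/\gamma})+1-r^{1/\gamma-1}=O(W^2)$. The result is
\begin{equation}\label{entropy}
\eta_t+(\psi\Pi)_x+vQ^2=N_1-\psi r_u+O(|Wr_p|),\qquad \zeta\zeta_t=N_2-\zeta r_s .
\end{equation}
Here, for $|x|>2$ and with $V_1=(W,\zeta)$,
\begin{equation}\label{N}
\begin{aligned}
N_1&=\bar u_x\Big(\frac{W\zeta}\gamma-\frac{\gamma+1}{2\gamma\bar p}W^2\Big)+\dot X\Big(\bar u_x\psi+\frac{\bar v\bar p_x}{\gamma\bar p}W\Big)\\
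&\quad+O\big(|V_1|(Q^2+\kk|Q|)+\kk(\kk+\eps_1)|V_1|^2+\eps_1\kk|\dot X||V_1|\big),\\
N_2&=O\big(|\zeta|(Q^2+\kk|Q|+\kk^2|W|+\kk^2|\dot X|)\big).
\end{aligned}
\end{equation}
For $|x|\le2$ we have $|N_1|+|N_2|\le C\eps_1Q^2+C\rho(|V|^2+Q^2+\dot X^2)$.

For positive weights $a(t,x)$ and $b(t,x)$, define
\begin{align*}
B&=a_t\eta+a_x\psi\Pi+\tfrac12b_t\zeta^2-avQ^2+aN_1+bN_2,\\
G&=aQ^2+\frac{a_x^2}a\psi^2+a\kk(W^2+\zeta^2)+a\kk^2\dot X^2 .
\end{align*}
Apart from the terms in $r_u,r_p,r_s$, the time derivative of $\int(a\eta+\frac12b\zeta^2)$ is $\int B$. The goal of this section is the following estimate for the 3-wave. In its statement and proof, spatial integrals are over $x>2$.

\begin{proposition}\label{oneside}
There are $c_0,C_0>0$ with the following property. For every $\vartheta>0$, if $L_0$ is large and $\eps_1$ is small, there are Lipschitz weights $a,b$ on $x\ge2$ and a functional $\cL(t)$ such that
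\begin{gather*}
a(t,2)=1,\qquad C_\vartheta^{-1}\le a,b\le C_\vartheta,\qquad 0\le\cL\le C_\vartheta\cE,\\
|a_x|\le C_0a,\qquad |a_t|\le C_0(|a_x|+\rho a),
\end{gather*}
and
\begin{equation}\label{oneside-est}
\frac{d\cL}{dt}+\int(B+c_0G)\le\vartheta\int a(\Pi_x^2+\Pi_t^2)+C_\vartheta\rho\,\cE .
\end{equation}
The constants $c_0,C_0$ do not depend on $\vartheta$.
\end{proposition}

\subsection{Rarefaction waves}

Take $a=1$, $\cL=0$ and $b=M\bar p$. Then $\kk=\bar u_x\le CL^{-1/2}$ and $b_t=-M\gamma\bar p\kk/\bar v$. For large $M$, the term $\frac12b_t\zeta^2$ and the first term of $N_1$ add up to at most $-c\kk|V_1|^2$. The other terms of \eqref{N} are absorbed when $\eps_1$ and $L^{-1/2}$ are small. Thus $B\le-cG$.

\subsection{Weak shocks}\label{sec:weak}

We adapt \cite{KVW23,KVW25}. Put $y=1-z$ and $y_*(t)=y|_{x=2}$, and take
\[
a=b=1+\sqrt\delta\,(y-y_*),\qquad\cL=0 .
\]
Then $\kk=\delta y_x\le C\delta^2$, $a_x=\kk/\sqrt\delta$ and $a_t=-(\sigma+\dot X)a_x+O(\rho)$. Let
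\begin{gather*}
A=\frac{(\gamma+1)\delta}{2v_r},\qquad \bar\psi=\int_{y_*}^1\psi\,dy,\qquad \mathbf g=(\psi-W/\sigma,\ \zeta),\\
I_1=\int\kk|V|^2,\qquad I_2=\int a_x|\mathbf g|^2,\qquad I_3=\int vQ^2 .
\end{gather*}
By \eqref{shift}, $\delta\dot X=2A\bar\psi$, so $\delta\dot X^2\le CI_1$. Also $\int\psi_x^2\le C(I_3+\delta^2I_1)$. Below, $o(1)$ is small when $\delta,\eps_1,y_*$ are small, and $y_*$ is small when $L_0$ is large.

Since $\sigma^2=\gamma p_m/v_r+O(\delta)$, the first three terms of $B$ equal
\[
-\tfrac\sigma2a_x|\mathbf g|^2-a_x\psi Q+O\big(a_x(\delta+|\dot X|+|V|)|V|^2+\rho|V|^2\big).
\]
The error terms satisfy
\begin{gather*}
\int a_x(|\psi Q|+\delta|V|^2)\le C\sqrt\delta\,(I_1+I_3),\qquad
|\dot X|\int a_x|V|^2\le C\eps_1\sqrt\delta\,|\dot X|\sqrt{I_1}\le C\eps_1I_1,\\
\int a_x|V|^3\le C\eps_1I_2+C\|\psi\|^2_{L^\infty(2,\infty)}\sqrt{I_1}\le C\eps_1(I_1+I_2+I_3).
\end{gather*}
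In \eqref{N}, substitute $W=\sigma\psi+O(|\mathbf g|)$ and $\bar p_x=\sigma\bar u_x(1+O(\delta))$. The two leading terms integrate to $A\int\psi^2dy$ and $-4A\bar\psi^2$. Young's inequality therefore gives
\[
\int a(N_1+N_2)\le\tfrac54A\int_{y_*}^1\psi^2dy-3A\bar\psi^2+C\sqrt\delta\,I_2+o(1)(I_1+I_3).
\]
The Poincar\'e inequality of \cite[Lemma 2.9]{KV}, rescaled to $(y_*,1)$, states that
\[
\int_{y_*}^1\psi^2dy-\frac{\bar\psi^2}{1-y_*}\le\frac12\int_{y_*}^1(y-y_*)(1-y)\psi_y^2\,dy .
\]
By \eqref{logistic}, $v_r^{-1}\int\psi_x^2\,dx=A\int y(1-y)\psi_y^2\,dy$. Hence
\[
I_3\ge2A\Big(\int\psi^2dy-\bar\psi^2\Big)-o(1)(I_1+I_3).
\]
Applying this to $\frac34I_3$, we find
\[
\int B\le-\tfrac14\Big(A\int\psi^2dy+\sigma I_2+I_3\Big)+o(1)(I_1+I_3)+C\rho\cE .
\]
Finally $I_1\le C(A\int\psi^2dy+\sqrt\delta I_2)$ and $\int G\le C(I_1+I_3)$. So \eqref{oneside-est} holds for $\delta\le\delta_*$, where $\delta_*$ depends only on $\gamma$ and $\cK$.

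\subsection{A Lyapunov functional for shocks of any strength}

Let $\delta>\delta_*$. The system is invariant under adding a constant to $u$, and under
\[
(v,u,p)(t,x)\mapsto(\alpha_1^2\alpha_2^{-1}v,\ \alpha_1u,\ \alpha_2p)(\alpha_2t,\alpha_1x).
\]
We use this to arrange that $\sigma=1$, $\delta=2/(\gamma+1)$ and $u_+=p_+$. The scaling factors lie in a compact set, so only the constants in Proposition \ref{oneside} change. We keep the names $2$, $3$ and $\Upsilon$ for their rescaled versions. Put
\begin{gather*}
\beta=\frac2{\gamma+1},\qquad d=1-2\beta\in(-1,1),\qquad \nu=\gamma p_+,\\
z=\frac1{1+\ee^\xi},\qquad\ell=1-z,\qquad k=z\ell .
\end{gather*}
The number $\nu$ lies in a compact subset of $(0,\infty)$, and $(\gamma-1)\beta=1+d$. By \eqref{profile} and \eqref{logistic},
\begin{gather*}
\bar v=\nu+1-\beta z,\qquad \bar u=\bar P,\qquad g:=\gamma\bar P=\nu+(2-\beta)z,\qquad v_r=\nu+\tfrac{1+d}2,\\
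z_x=-k,\qquad z_t=(1+\dot X)k,\qquad k_x=(2z-1)k,\qquad\kk=\beta k .
\end{gather*}

The \emph{flux variables} are
\begin{gather*}
\Phi=u+v-u_+-v_+=\psi+\phi,\qquad \Psi=u-P=\psi-\Pi,\\
Y=P\Phi-(\gamma-1)\big(e-\tfrac12u^2-e_++\tfrac12u_+^2\big).
\end{gather*}
They vanish on every translate of the profile. Since $u_x=(\gamma-1)e-Pv$,
\begin{equation}\label{Gamma}
\Gamma:=\Psi_x+Y=-P_x+P(u-u_+-v_+)+\tfrac{\gamma-1}2u^2+\text{const}.
\end{equation}
From \eqref{sys} and \eqref{Gamma} we obtain the exact equations
\begin{gather*}
\Phi_t=\Psi_x,\qquad Y_t=\gamma P\Psi_x+P_t\Phi-(\gamma-1)P_x\Psi,\\
v\Psi_t=\Gamma_x-P_x\Phi-(\gamma-1)u_x\Psi .
\end{gather*}
Define $Z$ by $Y=(\nu+\beta z)\Phi+(1+d)Z$. Then
\begin{equation}\label{flux}
\Phi_t=\Psi_x,\qquad Z_t=z\Psi_x+k\Psi+f_1,\qquad \bar v\Psi_t=\Gamma_x+\beta k\Phi+(1+d)k\Psi+f_2,
\end{equation}
where
\[
(1+d)f_1=\gamma\Pi\Psi_x+\Pi_t\Phi-(\gamma-1)\Pi_x\Psi,\qquad f_2=-\phi\Psi_t-\Pi_x\Phi-(\gamma-1)\psi_x\Psi .
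\]

We also use the abbreviations
\begin{gather*}
F=\frac\Psi z,\qquad\varphi=\frac{\Phi+\Psi}z,\qquad\varsigma=\frac Z{z^2},\qquad n=\frac{\bar v\Psi-Y}z,\\
j=F_x-n,\qquad h=F_t-F_x,\qquad m=2\nu+1 .
\end{gather*}
Define two densities and two fluxes:
\begin{align*}
E_0&=\frac1{2z}\Big[\bar v\Psi^2+(\nu+\beta z-d)\Phi^2+2d\Phi Z+\frac{Z^2}z\Big],\\
E_1&=\frac z4(n^2+j^2+m\ell F^2)+v_r\frac{\Phi^2}{2z}-m\frac{\Phi Z}z+(2\nu-d)\frac{Z^2}{2z^2}+\frac{\beta k}4\varphi^2,\\
J_0&=F\Gamma+\tfrac{1+d}2kF^2,\qquad
J_1=\tfrac z2j(F_t-j)-\tfrac m4kF^2-\tfrac{v_r}2zF^2 .
\end{align*}
Set $(E,J)=(E_0,J_0)$ if $d\le0$, that is, if $\gamma\le3$. Set $(E,J)=v_r(E_0,J_0)+d(E_1,J_1)$ if $d>0$.

\begin{lemma}\label{lyap}
We have $E\ge0$. If $f_1=f_2=\dot X=0$, solutions of \eqref{flux} satisfy $E_t=J_x-D$, where $D$ is a quadratic form in $(h,F_x,\varphi,\varsigma)$ with
\begin{equation}\label{coercive}
D\ge cz\,(F_x^2+\ell\varphi^2+k\varsigma^2).
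\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the case $d\le0$.} We have $\Psi_x=zF_x-kF$, $Z_t=z^2F_x$ and $(1/z)_t=-\ell/z$. Hence, for any $d$,
\begin{align*}
\partial_tE_0={}&F\big(\Gamma_x+\beta k\Phi+(1+d)k\Psi\big)+\big((\nu+\beta z-d)\Phi+dZ\big)(F_x-\ell F)+(dz\Phi+Z)F_x\\
&-\frac\ell{2z}\Big[(\nu+1)\Psi^2+(\nu-d)\Phi^2+2d\Phi Z+\frac{2Z^2}z\Big].
\end{align*}
Write $F\Gamma_x=(F\Gamma)_x-F_x(Y+zF_x-kF)$ and substitute $\Phi=z(\varphi-F)$. The terms containing an undifferentiated $F$ add up to $\frac{1+d}2(kF^2)_x$. We obtain $\partial_tE_0=\partial_xJ_0-D_0$ with
\[
D_0/z=F_x^2+d\ell F_x\varphi+\tfrac12(\nu-d)\ell\varphi^2+dk\varphi\varsigma+k\varsigma^2 .
\]
Completing the squares in $F_x$ and $\varsigma$ leaves $\ell(\frac{\nu-d}2-\frac{d^2}4)\varphi^2$. For $-1<d\le0$ this proves \eqref{coercive}. In this range $E_0$ is positive definite, because $\nu+\beta z-d>d^2z$.

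\emph{Step 2: the identity for $d>0$.} Note that $zj=\Gamma+(\ell-\bar v)\Psi$. Direct substitution in \eqref{flux} gives
\begin{equation}\label{nj}
n_t=j_x-F_x,\qquad j_t=F_{xt}-n_t,\qquad (zj)_x=z(\bar vh+\ell F_x-\beta k\varphi+m\ell F).
\end{equation}
The first two relations imply
\[
\partial_t\big[\tfrac z2(n^2+j^2)\big]=\big[zj(F_t-j)\big]_x-h(zj)_x+z\big[2jF_x-(1-\tfrac\ell2)F_x^2\big].
\]
Insert the third relation and $j=F_x-mF+(\nu+\beta z)\varphi+(1+d)z\varsigma$. This yields the first of the following identities. The other four come directly from \eqref{flux}.
\begin{align*}
\partial_t\big[\tfrac z2(n^2+j^2+m\ell F^2)\big]&=\big[zj(F_t-j)+\tfrac m2kF^2-mzF^2\big]_x-2mkzF^2\\
&\quad-z\big[\bar vh^2+\ell hF_x-\beta kh\varphi-(1+\tfrac\ell2)F_x^2\big]\\
&\quad+2zF_x\big[(\nu+\beta z)\varphi+(1+d)z\varsigma\big],\\
\partial_t(\Phi^2/2z)&=z\varphi F_x-\tfrac k2\varphi^2-\tfrac12(zF^2)_x,\\
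\partial_t(\Phi Z/z)&=z^2(\varphi+\varsigma)F_x-kz\varphi\varsigma-kzF^2-\tfrac12(z^2F^2)_x,\\
\partial_t(Z^2/2z^2)&=z^2\varsigma F_x-kz\varsigma^2,\\
\partial_t(k\varphi^2/2)&=k\varphi(h+2F_x)-\tfrac k2\varphi^2 .
\end{align*}
Multiply these by $\frac12$, $v_r$, $-m$, $2\nu-d$ and $\frac\beta2$, and add. The left side is $\partial_tE_1$, the flux is $J_1$, and the terms in $F^2$ and $\varsigma F_x$ cancel. Together with Step 1 we get $E_t=J_x-D$, where
\begin{align*}
D/z={}&\tfrac d2\bar vh^2+\tfrac d2\ell h\big(F_x-\beta(1+z)\varphi\big)+\big(\nu+\tfrac12-\tfrac{d\ell}4\big)F_x^2-d\ell(\nu+\beta)F_x\varphi\\
&+\ell\big(\tfrac{\nu v_r}2+\tfrac{d\beta}4\big)\varphi^2+(\nu+\beta)k\big[(1+2d)\varsigma^2-d\varphi\varsigma\big].
\end{align*}

\emph{Step 3: positivity for $d>0$.} Now $\beta<\frac12$, and
\begin{equation}\label{sig}
(1+2d)\varsigma^2-d\varphi\varsigma\ge-\tfrac d{12}\varphi^2 .
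\end{equation}
Expand in powers of $\nu$, as $D/z=T_0+\nu T_1+\frac12\nu^2\ell\varphi^2$. Here
\[
T_1=\tfrac d2h^2+F_x^2-d\ell F_x\varphi+\tfrac{1+d}4\ell\varphi^2+k\big[(1+2d)\varsigma^2-d\varphi\varsigma\big].
\]
Since $\frac{1+d}4>\frac d4+\frac d{12}$, we have $T_1\ge c(F_x^2+\ell\varphi^2+k\varsigma^2)$.

It remains to show that $T_0\ge0$. Put $\theta_0=(2+\ell)/12$. By \eqref{sig} and the identity $2\beta+d=1$,
\begin{align*}
T_0\ge{}&\beta\big[F_x^2-d\ell F_x\varphi+d^2\ell\theta_0\varphi^2\big]\\
&+d\Big[\frac{1-\beta z}2h^2+\frac\ell2hF_x-\frac{\ell(2-\ell)}2h\,\beta\varphi+\frac{2-\ell}4F_x^2+2\ell\theta_0(\beta\varphi)^2\Big].
\end{align*}
The first bracket is nonnegative because $\ell\le4\theta_0$. The minimum of the second over $F_x$ and $\varphi$ is $h^2$ times
\[
\frac{1-\beta z}2-\frac{\ell^2}{4(2-\ell)}-\frac{3\ell(2-\ell)^2}{8(2+\ell)}\ \ge\ \frac{1+\ell}4-\frac\ell4-\frac29\ >\ 0,
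\]
where we used $\ell(2-\ell)^2\le\frac{32}{27}$. This proves \eqref{coercive}. Finally,
\begin{align*}
E={}&\tfrac d4z(n^2+j^2+m\ell F^2)+\tfrac d4\beta k\varphi^2\\
&+\frac1{2z}\Big[v_r\bar v\Psi^2+v_r(\nu+\beta z)\Phi^2-2d(\nu+\beta)\Phi Z+(1+2d)(\nu+\beta)\frac{Z^2}z\Big].
\end{align*}
The last bracket is positive definite, because $\nu+\beta z\ge(\nu+\beta)z$ and $v_r>d$.
\end{proof}

We now return to the nonlinear problem. Let $H^2=Q^2+\Pi_x^2+\Pi_t^2$. By \eqref{pert},
\[
|(\Phi,\Psi,Z,\Psi_x,\Psi_t)|\le C(|V|+H+k|\dot X|),\qquad |(f_1,f_2)|\le C\eps_1(|V|+H+k|\dot X|).
\]
The computation above never differentiates $f_1$ or $f_2$. Therefore, for every $R$,
\begin{equation}\label{nonlin}
E_t=J_x-D+O_R\big(\eps_1(|V|^2+H^2+k^2\dot X^2)\big)\qquad\text{on }\xi\le R+1 .
\end{equation}
This is valid in our regularity class. Indeed $\Psi\in L^2_tH^1_{\rm loc}$, $\Psi_t\in L^2_tL^2_{\rm loc}$, and $\Gamma\in L^2_tH^1_{\rm loc}$ by \eqref{flux}. By \eqref{nj} we then have $j\in L^2_tH^1_{\rm loc}$ and $j_t\in L^2_tH^{-1}_{\rm loc}$, so the chain rule applies to $j^2$. The other quantities in $E$ have time derivatives in $L^2_{\rm loc}$.

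Expanding \eqref{Gamma} and the definition of $Y$ about the profile also gives
\begin{align}
Y&=g\psi-\bar v\Pi-\psi_x+O(\eps_1|\psi|)=g\psi-\bar vW+O((k+\eps_1)|V|),\label{Ylin}\\
(1+d)(z\Phi-Z)&=g\Phi-Y=\bar p\bar v\,\zeta+O((k+\eps_1)|V|).\label{Zlin}
\end{align}

\begin{lemma}[Matching behind the shock]\label{match}
There is $\Lambda\sim1$ such that, for $\xi\le0$,
\[
E+J-\Lambda(\eta-\psi\Pi)\ge\big(c-C(\ee^\xi+\eps_1)\big)|V|^2-C(H^2+k^2\dot X^2).
\]
\end{lemma}

\begin{proof}
The coefficients converge at the rate $\ee^\xi$ as $\xi\to-\infty$, and Young's inequality takes care of $Q,\Psi_x,\Psi_t$. It is therefore enough to prove positive definiteness in $V$ when $z=1$, $Q=\Psi_x=\Psi_t=0$, and the error terms in \eqref{Ylin} and \eqref{Zlin} are dropped. In this case $\bar v=v_r$, $g=v_r+1$, and substitution gives
\begin{align*}
E&=A\big[\tfrac12(v_r\Psi^2+Y^2/g)-\theta\Psi Y\big]+A'(\Phi-Z)^2,\\
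J&=A\big[\Psi Y-\tfrac\theta2(g\Psi^2+Y^2/v_r)\big].
\end{align*}
Here $(A,\theta)=(1,0)$ if $d\le0$, and $(A,\theta)=((1+d)v_r,\frac d{1+d})$ if $d>0$. We have $A'>0$ because $E$ is positive definite.

Let $\lambda=(1+1/v_r)^{1/2}$ be the sound speed at $U_r$, and put $\pi_\pm=\psi\pm W/\lambda$. From $\Psi=\psi-W$ and $Y=g\psi-v_rW$ we get $Y/(v_r\lambda)\mp\Psi=(\lambda\mp1)\pi_\pm$. Hence, for some $A''>0$,
\begin{align*}
E+J&=\tfrac14Av_r\big[-(\lambda-1)^3(1+\theta\lambda)\pi_+^2+(\lambda+1)^3(1-\theta\lambda)\pi_-^2\big]+A''\zeta^2,\\
\eta-\psi W&=\tfrac14\big[-(\lambda-1)\pi_+^2+(\lambda+1)\pi_-^2\big].
\end{align*}
It suffices to choose $\Lambda$ with
\begin{equation}\label{gap}
(\lambda-1)^2(1+\theta\lambda)<\frac{\Lambda}{Av_r}<(\lambda+1)^2(1-\theta\lambda).
\end{equation}
This is possible exactly when $\theta(\lambda^2+1)<2$. For $d\le0$ that condition is trivial. For $d>0$ it reads $d<2v_r$, which is true.
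\end{proof}

\subsection{Strong shocks}\label{sec:strong}

We prove Proposition \ref{oneside} for $\delta>\delta_*$. The parameters are chosen in this order: $K$ large, $R_0$ large, $\alpha$ small, and then $L_0$ and $\eps_1$. Put $R=2\log(1/\alpha)>R_0$, and define
\[
\chi=\varkappa(x-1)\cdot\begin{cases}\ee^{\alpha\xi},&\xi\le0,\\ 1,&0\le\xi\le R,\\ (R+1-\xi)_+,&\xi\ge R,\end{cases}
\qquad\Theta=\frac{(1+\alpha)\ee^{\xi/2}}{1+\alpha\ee^{\xi/2}} .
\]
The weights and the functional are
\[
(a,b)=\begin{cases}(K\alpha+\Lambda(1-\chi),\ K\alpha),&\xi\le0,\\ (K\alpha\Theta^3,\ K\alpha\Theta^5),&\xi\ge0,\end{cases}
\qquad \cL=\int\chi E+\alpha^{3/4}\dot X^2 .
\]
At the end we divide all three by $a(t,2)=K\alpha+\Lambda\sim1$. The bounds on $a,b,\cL$ required in Proposition \ref{oneside} are then immediate.

For $\xi\ge0$ we have $1\le\Theta\le\ee^{\xi/2}$ and $\frac14\Theta\ee^{-\xi/2}\le\Theta_x/\Theta\le\frac12$. For $\xi\le0$ and $x\ge3$ we have $a\le\alpha(K+\Lambda|\xi|)$ and $|a_x|=\Lambda\alpha\ee^{\alpha\xi}$. Consequently, on $x\ge3$,
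\begin{equation}\label{wts}
ak\le C_K\ee^{-|\xi|/2}|a_x|,\qquad \int\frac{a^2k^2}{|a_x|}\le C_K\alpha,\qquad bk\le Ca,
\end{equation}
and for $\xi\ge0$,
\begin{equation}\label{wts2}
a_x\le\tfrac32a,\qquad a_x\le b_x,\qquad b^2k^2\le C\ee^{-\xi}ab_x .
\end{equation}
Introduce
\[
\cS=\int\chi D+\int aQ^2+\int_{|\xi|>R_0}|a_x||V|^2,\qquad \cI=\int_{|\xi|\le R_0}|V|^2+\dot X^2 .
\]

\smallskip\noindent$\bullet$ {\bf Step 1: the outer estimate.} We claim that
\begin{equation}\label{outer}
\frac d{dt}\int\chi E+\int B\le-c\,\cS+C_{K,R_0}\alpha\,\cI+\frac CK\int a(\Pi_x^2+\Pi_t^2)+C_\alpha\rho\cE .
\end{equation}
By \eqref{nonlin}, the left side is the integral of $\chi_tE-\chi_xJ-\chi D+B$, plus a remainder. Since $\chi\le C_\alpha|a_x|\le C_\alpha a$, the remainder is absorbed in the right side when $\eps_1$ is small. On $x\ge3$, the weights $\chi,a,b$ satisfy $\partial_t=-(1+\dot X)\partial_x$.

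\emph{The terms $N_1,N_2$.} By \eqref{N} and $bk\le Ca$,
\[
|aN_1+bN_2|\le\tfrac1{40}avQ^2+Cak|V|^2+Cak|\dot X||V|+Cbk|\zeta||Q| .
\]
On $|\xi|>R_0$, the second term is a small multiple of $|a_x||V|^2$ by \eqref{wts}. By Young's inequality and \eqref{wts}, the third contributes a small multiple of $\int|a_x||V|^2$, plus $C_K\alpha\dot X^2$. For $\xi\ge R_0$, the fourth is at most $C\ee^{-R_0/2}(b_x\zeta^2+aQ^2)$ by \eqref{wts2}. For $\xi\le0$ we have $b\le a$, so the fourth is bounded like the first two. On $|\xi|\le R_0$ the weights are $O_{K,R_0}(\alpha)$, so these terms cost only $C_{K,R_0}\alpha\cI$ and a small multiple of $\int aQ^2$.

\emph{The region $\xi\le0$, $x\ge3$.} Here $b_t=0$ and $a_x=-\Lambda\chi_x$. The terms with derivatives of the weights equal
\[
-\chi_x\big[E+J-\Lambda(\eta-\psi\Pi)\big]+O\big(\eps_1\chi_x(|V|^2+H^2)\big).
\]
Lemma \ref{match} produces $-c|a_x||V|^2$ on $\xi<-R_0$. The errors are at most $C_{R_0}\alpha\cI+\frac CK\int aH^2$, because $\chi_x\le\alpha\le a/K$.

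\emph{The region $0\le\xi\le R_0$.} Here $\chi_x=0$. The terms with $a_t,a_x,b_t$ contribute at most $C_{K,R_0}\alpha\cI$ and a small multiple of $\int aQ^2$.

\emph{The region $\xi\ge R_0$.} By \eqref{wts2}, $\frac9{10}avQ^2\ge\frac35a_xvQ^2$. As $\xi\to\infty$, the quadratic part of $\eta-\psi\Pi+\frac35vQ^2$ tends to
\[
\frac{\nu+1}{2\nu}\Big(W-\frac{\nu\psi}{\nu+1}\Big)^2+\frac{\psi^2}{2(\nu+1)}+\psi Q+\frac35(\nu+1)Q^2 .
\]
This form is positive definite, since $\frac35>\frac12$. Thus
\[
a_t\eta+a_x\psi\Pi+\tfrac12b_t\zeta^2-\tfrac9{10}avQ^2\le-ca_x|V|^2-\tfrac18b_x\zeta^2 .
\]

\emph{The cut-off at $R\le\xi\le R+1$.} By \eqref{Zlin}, $|Z|\le C(|\zeta|+(z+\eps_1)|V|)$. Hence
\[
|E|+|J|\le C\ee^R(|V|^2+H^2+k^2\dot X^2)+C\ee^{2R}(\zeta^2+\eps_1^2|V|^2).
\]
On this interval $a\sim a_x\sim K\ee^R$, $b_x\sim K\ee^{2R}$ and $\ee^Rk^2\le\alpha^2$. For large $K$, these terms are controlled by the preceding estimate and the right side of \eqref{outer}.

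\emph{The cut-off at $2\le x\le3$.} Here $\chi$, its first derivatives and $k$ are at most $C_\alpha\rho$, once the constant $c$ in $\rho$ is decreased. The integrand is at most $-\frac12avQ^2+C_\alpha\rho(|V|^2+H^2+\dot X^2)$. The term $\rho H^2$ is absorbed when $L_0$ is large. This proves \eqref{outer}.

\smallskip\noindent$\bullet$ {\bf Step 2: the shock layer.} Let $I$ be the interval $-R_0-\alpha^{-1/2}\le\xi\le-R_0$. On $I$ we have $\chi,z\ge\frac12$ and $a,|a_x|\ge c\alpha$. Thus $\int_IF^2\le C\cS/\alpha$, and $\int_IF_x^2\le C\cS$ by \eqref{coercive}. It follows that
\[
F^2|_{\xi=-R_0}\le C\Big(|I|^{-1}\int_IF^2+|I|\int_IF_x^2\Big)\le C\alpha^{-1/2}\cS .
\]
Using \eqref{coercive} again, we obtain
\begin{equation}\label{inner}
\int_{|\xi|\le R_0}|(\Phi,\Psi,Z)|^2\le C_{R_0}\alpha^{-1/2}\cS .
\end{equation}
Since $g-\bar v=2z-1=k_x/k$, the first relation in \eqref{Ylin} reads
\[
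k(\psi/k)_x=\bar v\Psi-Y+O(\eps_1|\psi|).
\]
Also $\int\Upsilon\psi=\dot X$ and $\int\Upsilon k\ge c$, and we may assume that $\Upsilon$ is supported in $|\xi|<R_0$. Integrating the differential equation bounds $\psi$ in $H^1(|\xi|\le R_0)$ by the $L^2$ norm of $(\Psi,Y)$ there, plus $|\dot X|$. The relations $\phi=\Phi-\psi$, $\Pi=\psi-\Psi$ and $vQ=\psi_x-\bar q\phi$ then bound $W$ and $\zeta$. Therefore
\begin{equation}\label{Ibound}
\cI\le C_{R_0}(\alpha^{-1/2}\cS+\dot X^2).
\end{equation}
Differentiating \eqref{shift} gives
\[
\ddot X=-\int\Upsilon'\Psi-\dot X\int(\beta k\Upsilon+\Upsilon'\psi).
\]
Hence, by \eqref{inner},
\begin{equation}\label{Xdd}
\frac d{dt}\dot X^2+c\dot X^2\le C_{R_0}\alpha^{-1/2}\cS .
\end{equation}

\smallskip\noindent$\bullet$ {\bf Step 3: conclusion.} Add $\alpha^{3/4}$ times \eqref{Xdd} to \eqref{outer}, and use \eqref{Ibound}. For small $\alpha$,
\[
\frac{d\cL}{dt}+\int B\le-c(\cS+\alpha^{3/4}\dot X^2)+\frac CK\int a(\Pi_x^2+\Pi_t^2)+C_\alpha\rho\cE .
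\]
On the other hand, \eqref{wts} and \eqref{Ibound} give
\[
\int G\le C\cS+C_{K,R_0}\alpha\cI+C_\alpha\rho\cE\le C(\cS+\alpha^{3/4}\dot X^2)+C_\alpha\rho\cE .
\]
The unsubscripted constants do not depend on $K$. Taking $K\ge C/\vartheta$ completes the proof of Proposition \ref{oneside}. \qed

\section{Proof of Proposition \ref{apriori}}

Apply Proposition \ref{oneside} to the 3-wave, and by symmetry to the 1-wave. Call the two functionals $\cL_3$ and $\cL_1$, and set $a=b=1$ on $|x|<2$. Then $a$ is Lipschitz on $\R$. After decreasing $c_0$, we have $\int_{-2}^2(B+c_0G)\le C\rho\cE$. From now on, spatial integrals are over $\R$.

\subsection{Estimates for the effective pressure}

\begin{lemma}\label{high}
There are $M,c_1,C_1>0$, independent of $\vartheta$, such that $\mathcal H=\int a(\Pi_x^2+M\psi\Pi_x)$ satisfies
\[
\frac{d\mathcal H}{dt}+c_1\int a(\Pi_x^2+\Pi_t^2)\le C_1\int G+C_\vartheta\big(\rho\cE+\|(r_u,r_P)\|^2\big).
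\]
\end{lemma}

\begin{proof}
Test the last equation of \eqref{pert} with $a\Pi_t$. Since $|a_t|+|a_x|\le Ca$,
\[
\frac d{dt}\int a\Pi_x^2+c\int a\Pi_t^2\le C\int a\Pi_x^2+C\int af^2 .
\]
The first equation of \eqref{pert} gives
\[
\frac d{dt}\int a\psi\Pi_x+\int a\Pi_x^2=\int\big[a_t\psi\Pi_x+a(\dot X\bar u_x-r_u)\Pi_x-(a\psi)_x\Pi_t\big].
\]
Add a large multiple $M$ of this identity to the preceding inequality, and apply Young's inequality. The remaining terms are $af^2$, $a\psi_x^2$, $(a_t^2+a_x^2)\psi^2/a$, $a\kk^2\dot X^2$ and $ar_u^2$. By \eqref{fbound}, their integrals are bounded as claimed.
\end{proof}

Choose $\theta_1>0$ so small that $\theta_1C_1\le c_0/2$ and $\theta_1M^2\le\frac12$. Then fix $\vartheta=\theta_1c_1/2$. All constants now depend only on $\gamma$ and $\cK$. Define
\[
\mathcal F=\int\big(a\eta+\tfrac12b\zeta^2\big)+\cL_1+\cL_3+\theta_1\mathcal H .
\]
By \eqref{pert}, $\int v\Pi^2=\int\Pi(vW+\bar q\phi)+\int\psi\Pi_x$. So $\|\Pi\|\le C(\|V\|+\|\Pi_x\|)$, and $\mathcal F\sim\cE$. Combining \eqref{entropy}, Proposition \ref{oneside} and Lemma \ref{high}, we obtain
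\[
\frac{d\mathcal F}{dt}+c\cD\le C\Big(\rho\cE+\|\psi\|_{L^\infty}\|r_u\|_{L^1}+\cE^{1/2}\|(r_p,r_s)\|+\|(r_u,r_P)\|^2\Big).
\]
By \eqref{fbound}, $\|\psi\|_{L^\infty}\le C(\cE\cD)^{1/4}$. Put $\cN^2=\sup_{[t_0,T]}\cE+\int_{t_0}^T\cD\,dt$. H\"older's inequality and Lemma \ref{res} give $\cN^2\le C(\cE(t_0)+\omega\cN^2+\omega\cN+\omega^2)$. For small $\omega$, therefore,
\begin{equation}\label{energy}
\cN^2\le C(\cE(t_0)+\omega^2).
\end{equation}
In particular, $\psi$, $\Pi$ and $\dot X$ are uniformly $O(\cN)$.

\subsection{Estimates along particle paths}

\begin{lemma}\label{paths}
Under \eqref{ass},
\begin{equation}\label{sup}
\sup_{[t_0,T]}\|(W,\zeta)\|_{L^\infty}\le C\big(\|V(t_0)\|_{L^\infty}+\cN+\omega\big).
\end{equation}
If $T=\infty$ and $\|(\psi,\Pi)\|_{L^\infty}\to0$, then $\|Q\|_{L^\infty}\to0$ and $\zeta(t)$ converges in $L^\infty$. Moreover, the global solution satisfies assertion \textup{(v)} of Theorem \ref{main}.
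\end{lemma}

\begin{proof}
Let $\Pi^\sharp$ solve $\Pi^\sharp_t+\Pi^\sharp=\Pi_t$ with $\Pi^\sharp(t_0)=0$. Then
\[
\Pi^\sharp=\int_{t_0}^t\ee^{\tau-t}\Pi_t\,d\tau=\Pi-\ee^{t_0-t}\Pi(t_0)-\int_{t_0}^t\ee^{\tau-t}\Pi\,d\tau .
\]
The first formula bounds $\Pi^\sharp$ in $L^2L^2$ by $C\cN$. The second gives the same bound for $\Pi^\sharp_x$ in $L^2L^2$ and for $\Pi^\sharp$ in $L^\infty L^\infty$. Hence $\int\|\Pi^\sharp\|_{L^\infty}^2dt\le C\cN^2$.

With $\Omega=\gamma P+q+\bar q$, the equation for $W$ becomes
\begin{equation}\label{ode}
(Q+\Pi^\sharp)_t+\Omega(Q+\Pi^\sharp)=(\Omega-1)\Pi^\sharp-\gamma\bar q\Pi+\dot X\bar p_x-r_p .
\end{equation}
The coefficient $\Omega=\gamma\bar p+O(\kk+\eps_1)$ may be negative inside a strong shock. However, \eqref{cross} gives $\int_\tau^t\kk\le C\sqrt{t-\tau}$, and so
\begin{equation}\label{decay}
\exp\Big(-\int_\tau^t\Omega\Big)\le C\ee^{-c(t-\tau)}\qquad\text{uniformly in }x .
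\end{equation}
By \eqref{cross} and Lemma \ref{res}, the right side of \eqref{ode} has norm at most $C(\cN+\omega)$ in $L^\infty_xL^2_t$. Duhamel's formula yields
\begin{equation}\label{Qest}
\sup_t\|Q\|_{L^\infty}^2+\sup_x\int_{t_0}^TQ^2dt\le C\big(\|Q(t_0)\|_{L^\infty}^2+\cN^2+\omega^2\big).
\end{equation}
This bounds $W=Q+\Pi$. For the entropy, \eqref{pert} gives
\begin{equation}\label{zt}
|\zeta_t|\le C\big(Q^2+\kk|Q|+\kk^2(|W|+|\dot X|)+\rho+|r_s|\big).
\end{equation}
Integrating in time and using \eqref{cross} and \eqref{Qest}, we obtain \eqref{sup}.

Now suppose that $\|(\psi,\Pi)\|_{L^\infty}\to0$. Then $\Pi^\sharp$ and the right side of \eqref{ode} tend to zero uniformly. By \eqref{decay}, so do $Q$ and $W$. Duhamel's formula started at a large time $T'$ shows that $\sup_x\int_{T'}^\infty Q^2dt\to0$ as $T'\to\infty$. By \eqref{zt}, also $\sup_x\int_{T'}^\infty|\zeta_t|\,dt\to0$, so $\zeta(t)$ converges in $L^\infty$.

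Finally, let $V(0)\in H^1$. The right sides of the equations for $p$ and $s$ in \eqref{sys} depend only on $p$ and $P$. We may therefore differentiate them in $x$, using difference quotients. On $[0,t_0]$, Gronwall's inequality and Lemma \ref{local} give (v). For $t\ge t_0$ we find
\begin{align*}
|W_{xt}+(\gamma P+2q)W_x|&\le C\big(|\Pi_x|+\kk(|W|+|Q|+|\dot X|)+|r_{p,x}|\big),\\
|\zeta_{xt}|&\le C(|Q|+\kk)\big(|W_x|+|\Pi_x|+|Q|+\kk|W|+\kk|\dot X|\big)+C\rho\mathbf 1_{|x|\le2}+|r_{s,x}| .
\end{align*}
The coefficient $\gamma P+2q$ also satisfies \eqref{decay}. So the first inequality bounds $W_x$ in $L^\infty L^2\cap L^2L^2$ by $C(\|W_x(t_0)\|+\cN+\omega)$. In the second, $|Q|+\kk$ is bounded in $L^\infty_xL^2_t$, and the factor that multiplies it is controlled in $L^2_xL^2_t$. The Cauchy-Schwarz inequality in $t$ then bounds $\zeta_x$ in $L^\infty L^2$, which proves (v).
\end{proof}

\subsection{Conclusion}

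The estimates \eqref{energy} and \eqref{sup}, together with $\|\psi\|_{L^\infty}\le C\cN$, prove Proposition \ref{apriori}. This completes the proof of Theorem \ref{main}.

\end{document}
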